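# The Pass Complexity of Catalytic Streaming

Claude

*Autonomous unpublished manuscript*

## Abstract

A catalytic streaming algorithm has a small clean memory and a large memory whose arbitrary initial content must be restored. Kaplan, Kaplan and Kaplan evaluated polynomials of degree $D$ in $D+1$ passes. They asked how the number of passes must depend on the degree, and which other problems benefit from catalytic memory. We prove three main results.

1. Every Boolean function of an $N$-bit stream can be computed in $O(\log N)$ passes, with one clean bit and $O(N^2\log N)$ catalytic bits. The previous bound with polynomial catalytic memory was $O(N/\log N)$ passes.
2. With unrestricted catalytic memory, three passes suffice for every function. For polynomials of constant degree, polynomial catalytic memory is enough.
3. Two passes do not suffice, whatever the amount of catalytic memory. They require $\Omega(n)$ clean bits for the frequency moments $F_0$ and $F_k$, $k\ge3$, and $\Omega(n^2)$ clean bits for triangle counting.

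The algorithms are nonuniform for arbitrary functions and uniform for explicit polynomials of low degree. The first result also gives private information retrieval for $K$-bit databases with polylogarithmic communication and $O(\log\log K)$ servers.

## 1. Introduction

### 1.1 The model

A stream consists of $m$ items from a universe of size $n$. A *configuration* consists of $s$ clean bits, initially zero, and a catalytic string, initially an arbitrary $\tau$. A $p$-pass algorithm reads the stream $p$ times in the same order. Each new configuration is a function of the previous one, the current item and the step number. At the end, the clean bits must determine the output and the catalytic string must equal $\tau$.

A randomized algorithm is a distribution over such algorithms. Each of them must restore $\tau$. For every stream and every $\tau$, the output must be correct with probability at least $2/3$.

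As in catalytic communication [PSW25] and catalytic branching programs [Pot17], this definition does not restrict the transition functions. We call an algorithm *uniform* if a Turing machine carries it out with all scratch space, counters and addresses charged to the clean memory. That is the definition of [KKK26]. Our lower bound holds for nonuniform algorithms. For the upper bounds we state when they are uniform.

In the upper bounds we regard the stream as a string $x\in\{0,1\}^N$, with $N\ge2$. Writing the items in binary gives $N=m\lceil\log n\rceil$. Writing them as indicator vectors gives $N=nm$ and makes every item frequency a linear function of $x$.

Outputs lie in $R=\mathbb Z/2^w\mathbb Z$. The *degree* of $f:\{0,1\}^N\to R$ is the degree of its unique multilinear polynomial, so it is at most $N$. Degree bounds $D$ for $f$ satisfy $1\le D\le N$. Logarithms are binary unless a base is shown.

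### 1.2 Previous results

Catalytic computation is due to Buhrman et al. [BCKLS14]. Catalytic streaming was introduced independently in [KKK26] and [BCC+26].

**Specific problems.** Both papers compute every frequency moment, including $F_0$, in four passes, and $F_2$ in two. Becker et al. [BCC+26] compute $F_3$ and count triangles in three passes. A polynomial of degree $D$ in the frequencies can be evaluated in $D+1$ passes, or in four passes with catalytic memory exponential in $D$ [KKK26, AFMSV25]. Vinciguerra [Vin26] reduced the memory of the four-pass algorithm for moments.

**Arbitrary functions.** Potechin's programs [Pot17] read each bit four times and use exponential memory. The matching-vector method of Henzinger, Pyne and Ragavan [HPR26] uses $O_\varepsilon(1)$ input accesses and $2^{N^\varepsilon}$ catalytic bits. With polynomial memory, the best method known to us is Cook–Mertz interpolation [CM24]. It takes $O(N/\log N)$ passes when the bits are grouped into blocks.

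**Lower bounds.** Catalytic memory does not help in one pass [KKK26, BCC+26]. Beyond one pass, lower bounds were known only for restricted algorithms. These are the two-pass class defined in [KKK26], and passive-output register programs in characteristic zero, which need four input accesses for degree at least three [Vin26].

### 1.3 New results

**Theorem 1 (polynomial memory).** Let $f:\{0,1\}^N\to R$ have degree at most $D$, and put $L=\lfloor\log_{6/5}D\rfloor+2$. Then $f$ can be computed in $9L$ passes with $w$ clean bits and $2N+3N^2Lw$ catalytic bits.

If $f$ can be evaluated in space $S\ge D\log N+w$, the algorithm can be made uniform with $O(SL)$ clean bits.

Thus the $D+1$ passes of [KKK26] drop to $O(\log D)$, with catalytic memory polynomial in all parameters. Taking $D=N$ covers every function.

**Theorem 2 (three passes).** Every $f:\{0,1\}^N\to R$ of degree at most $D$ can be computed in three passes with $w$ clean bits and $wN^{O(D)}$ catalytic bits.

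If $D$ is constant and $f$ can be evaluated in space $O(w+\log N)$, the algorithm can be made uniform with $O(w+\log N)$ clean bits.

**Theorem 3 (two passes).** Consider randomized two-pass algorithms with any amount of catalytic memory.

- For $k=0$ and every integer $k\ge3$, computing $F_k$ exactly requires $\Omega(n)$ clean bits, already on streams of length $O(n)$.
- Counting the triangles of an $n$-vertex graph exactly requires $\Omega(n^2)$ clean bits.

Theorems 2 and 3 give exact pass complexities in the uniform model of [KKK26].

**Corollary 4.** With logarithmic clean memory and polynomial catalytic memory, exactly three passes are needed for triangle counting and for $F_k$, for every fixed $k\ge3$. Three passes also suffice to count the copies of any fixed subgraph.

This answers the first open problem of [KKK26], which asks for general lower bounds relating passes to degree. Degree three can force three passes. No degree forces a fourth unless the catalytic memory is restricted.

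We also obtain a point between Theorems 1 and 2. It is the only result here whose proof relies on an external theorem, due to Ball, Podolskii and Prior [BPP26].

**Theorem 5 (six passes).** Every $f:\{0,1\}^N\to\{0,1\}$ can be computed in six passes with $O(1)$ clean bits and $N^{O(\log N)}$ catalytic bits.

For arbitrary Boolean functions and $O(\log N)$ clean bits, the pass bounds are now as follows.

| Catalytic bits | Previously | This paper |
|---|---|---|
| $N^{O(1)}$ | $O(N/\log N)$ | $O(\log N)$ |
| $N^{O(\log N)}$ | no constant bound | $6$ |
| unrestricted | between $2$ and $4$ | exactly $3$ |

The identity behind Theorem 1 has a consequence outside streaming.

**Corollary 6 (private information retrieval).** For databases of $K$ bits there is a perfectly private one-round retrieval scheme with $q=O(\log\log K)$ non-colluding servers. Each server receives $O(\log^2K\cdot\log\log K)$ bits and returns one bit.

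There is also a binary linear code of length $2^{O(\log^2K\log\log K)}$ with a $q$-query local decoder. When a fraction $\delta$ of the codeword is corrupted, the decoder errs with probability at most $q\delta$.

To our knowledge, polylogarithmic communication previously required $(\log K)^{\Omega(1)}$ servers. The classical interpolation schemes use about $\log K/\log\log K$ [CGKS98]. The two-server scheme of [BPP26] has communication $(\log K)^{O(\log\log K)}$, and its authors ask whether more servers can improve their bounds. Corollary 6 shows that $O(\log\log K)$ servers reduce the exponent to $2+o(1)$.

## 2. Polynomial memory and logarithmically many passes

We build on an idea of [BPP26]. Suppose one sees a bit $u$ and a masked product $\beta+\gamma u$, where $\gamma$ is a hidden bit and $\beta$ is a pad. Formal division by $u$ gives a noisy copy $\gamma+\beta/u$ of the hidden bit. Feeding such copies to a polynomial that is flat at Boolean points leaves an error of lower degree in the visible bits.

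In [BPP26], each stage must hide the pads of all earlier stages. This multiplies the size by $N^{O(1)}$ per stage. The process also stops at degree $\Theta(\log N)$, which leaves $N^{\Theta(\log N)}$ terms. We remove both costs.

- We restore each block of pads before the next stage. Old pads then become known parameters and never need to be hidden.
- We split the input into three shares and choose, for each monomial, which share to hide. The hidden degree is then at most a third of the total, and the reduction continues until nothing remains.

### 2.1 A polynomial for AND that tolerates errors

The following is a multilinear counterpart of the flat extension in [BPP26].

**Lemma 7.** For all $\ell,d\ge0$ there is an integer polynomial $P_{\ell,d}$ in the entries of an $\ell\times(\ell+2d)$ matrix $y$ with the following properties.

1. Every monomial has degree at most one in the variables of each column.
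2. Let $\gamma\in\{0,1\}^\ell$, and let $\Gamma$ be the matrix all of whose columns equal $\gamma$. If a Boolean matrix $y$ differs from $\Gamma$ in at most $d$ entries, then $P_{\ell,d}(y)=\gamma_1\cdots\gamma_\ell$.

*Proof.* Put $P_{0,d}=1$ and use induction on $\ell$. Let $M_k$ be the multilinear polynomial for the majority of $y_{1,1},\dots,y_{1,2k+1}$, and put $M_{-1}=0$.

Let $Q_k$ be $P_{\ell-1,d-k}$ applied to rows $2,\dots,\ell$ and columns $2k+2,\dots,\ell+2d$. There are exactly $(\ell-1)+2(d-k)$ such columns. Define

$$P_{\ell,d}=\sum_{k=0}^{d}(M_k-M_{k-1})\,Q_k .$$

The two factors of each summand use disjoint columns, which gives property 1.

Suppose $y$ has $e$ errors in its first row. Then $M_k(y)=\gamma_1$ for $k\ge e$, so the summands with $k>e$ vanish. For $k\le e$, the other rows contain at most $d-e\le d-k$ errors, so $Q_k(y)=\gamma_2\cdots\gamma_\ell$. The sum therefore telescopes to $M_e(y)\gamma_2\cdots\gamma_\ell=\gamma_1\cdots\gamma_\ell$. ∎

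For Boolean $\gamma$ and a matrix $\epsilon$ of indeterminates, expand

$$P_{\ell,d}(\Gamma+\epsilon)=\sum_E c_E(\gamma)\prod_{(i,j)\in E}\epsilon_{ij}.$$

Here $E$ ranges over sets with at most one entry in each column, and $c_\emptyset(\gamma)=\gamma_1\cdots\gamma_\ell$.

Flipping the entries in $E$ means setting $\epsilon_{ij}=1-2\gamma_i=\pm1$ on $E$, and $\epsilon_{ij}=0$ elsewhere. Property 2 and induction on $|E|$ therefore give

$$c_E(\gamma)=0\qquad\text{for }1\le|E|\le d.$$

For $r\ge\ell+2d$, define

$$\widehat P(u,v)=u_1\cdots u_r\;P_{\ell,d}\big((v_{ij}/u_j)_{i,j}\big).$$

By property 1 this is an integer polynomial, so evaluating it requires no division. Substituting $v_{ij}=\beta_{ij}+\gamma_iu_j$ gives, for every Boolean $\gamma$,

$$\widehat P(u,v)=\prod_{i=1}^{\ell}\gamma_i\prod_{j=1}^{r}u_j+\sum_{|E|>d}c_E(\gamma)\prod_{(i,j)\in E}\beta_{ij}\prod_{j\in[r]\setminus\operatorname{col}(E)}u_j, \tag{1}$$

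where $\operatorname{col}(E)$ is the set of columns that meet $E$. This is an identity of integer polynomials in $u$ and $\beta$, so it holds over $R$.

### 2.2 Reducing the degree

Let $z=(z^0,z^1,z^2)$ consist of three *shares* in $\{0,1\}^N$, indexed modulo 3. Define the $h$-th *view* by

$$V_h=(z^{h+1},z^{h+2}).$$

Let $\Phi_h\in R^{N^2}$ list the products $z_i^{h+1}z_j^{h+2}$. It is determined by $V_h$. The vector $\Phi(z)=(\Phi_0,\Phi_1,\Phi_2)$ lists all products of two bits from different shares.

**Lemma 8.** Let $F:\{0,1\}^{3N}\to R$ have degree at most $\Delta$. There are functions $G_0,G_1,G_2$, depending linearly on $F$, with the following property. For every fixed $\beta\in R^{3N^2}$, the function

$$z\longmapsto F(z)-\sum_{h=0}^2G_h\big(V_h,\ \beta+\Phi(z)\big)$$

has degree at most $5\Delta/6$. If $\Delta<3$, it is identically zero.

*Proof.* By linearity it suffices to treat one monomial, of degree $e\le\Delta$. Choose a share $h$ containing the fewest of its variables. Call these variables $\gamma_1,\dots,\gamma_\ell$ and call the others $u_1,\dots,u_r$. Then $\ell\le e/3$ and $r=e-\ell$. Set the two functions other than $G_h$ to zero.

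If $\ell=0$, the monomial is determined by $V_h$, and we let $G_h$ equal it. This case always applies when $e<3$.

Otherwise put $d=\lfloor(r-\ell)/2\rfloor$. The bits $u_j$ belong to $V_h$. Each product $\gamma_iu_j$ is a coordinate of $\Phi(z)$, so the second argument of $G_h$ supplies $v_{ij}=\beta_{ij}+\gamma_iu_j$. Let $G_h=\widehat P(u,v)$.

By (1), every term of the difference contains at most $r-d-1$ of the variables $u_j$. Its coefficient is a function of the $\ell$ Boolean variables $\gamma_i$, so it has degree at most $\ell$. The difference thus has degree at most $e-(d+1)$. Finally,

$$d+1>\frac{r-\ell}{2}=\frac{e-2\ell}{2}\ge\frac e6 .\qquad∎$$

Now let $f$ and $L$ be as in Theorem 1. Start with

$$F^{(1)}(z)=f(z^0\oplus z^1\oplus z^2),$$

which has degree at most $3D$.

Suppose $F^{(k)}$ has been defined for each choice of $\beta_1,\dots,\beta_{k-1}$. For each such choice, apply Lemma 8 to $F^{(k)}$ with a new block of pads $\beta_k$. Call the three functions $G_{k,h}$ and the difference $F^{(k+1)}$.

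For every choice of the pads, $\deg F^{(k)}\le3D(5/6)^{k-1}$. Hence $\deg F^{(L)}<3$ and $F^{(L+1)}=0$. Summing the stages gives, for all $z$ and all pads,

$$f(z^0\oplus z^1\oplus z^2)=\sum_{k=1}^{L}\sum_{h=0}^{2}G_{k,h}\big(V_h,\ \beta_1,\dots,\beta_{k-1},\ \beta_k+\Phi(z)\big). \tag{2}$$

Each $G_{k,h}$ depends linearly on $f$.

### 2.3 Proof of Theorem 1

The catalytic memory holds two $N$-bit registers $A,B$, and $L$ blocks of $3N^2$ elements of $R$. Call their initial contents $z^1,z^2,\beta_1,\dots,\beta_L$. Define $z^0=x\oplus z^1\oplus z^2$.

Every pass performs the same operation, one coordinate at a time:

$$(A,B)\leftarrow(B,\ A\oplus B\oplus x).$$

Three passes take $(A,B)$ through $V_0\to V_1\to V_2\to V_0$. Call these three passes a *tour*. For each $k=1,\dots,L$, make three tours.

1. At each view $V_h$, add $\Phi_h$ to the corresponding part of block $k$. After this tour the block holds $\beta_k+\Phi(z)$.
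2. At each view $V_h$, add the term $G_{k,h}$ of (2) to a clean accumulator. All its arguments are in memory, because the earlier blocks have been restored.
3. At each view $V_h$, subtract $\Phi_h$ from block $k$.

After $9L$ passes the catalytic memory is restored. By (2), the accumulator holds $f(x)$.

**Uniformity.** Every $F^{(k)}$ has degree at most $3D$. A monomial of that degree, or a point of Hamming weight at most $3D$, can be stored in $O(D\log N)$ bits.

By Möbius inversion, a coefficient of $F^{(k)}$ is an alternating sum of its values at such points. A value of $G_{k,h}$ or of $F^{(k+1)}$ is a sum over the monomials of $F^{(k)}$. Each summand needs one coefficient of $F^{(k)}$ and at most one value of $\widehat P$.

Unrolling Lemma 7 writes $\widehat P$ as a sum, over tuples with $k_1+\dots+k_\ell\le d$, of products of homogenized differences of majorities. Each majority is an explicit sum over assignments to at most $3D$ bits. So $\widehat P$ can be evaluated in space $O(D\log N+w)$.

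The pads are read from the catalytic memory when needed. The recursion has depth $O(L)$ and uses $O(S)$ bits per level. ∎

### 2.4 Proof of Corollary 6

Regard the database as a function $f:\{0,1\}^N\to\mathbb F_2$ with $N=\lceil\log K\rceil$, and take $D=N$.

To retrieve $f(x)$, the user chooses $z^1,z^2,\beta_1,\dots,\beta_L$ uniformly and sets $z^0=x\oplus z^1\oplus z^2$. Server $(k,h)$ receives

$$\big(V_h,\ \beta_1,\dots,\beta_{k-1},\ \beta_k+\Phi(z)\big)$$

and returns $G_{k,h}$. By (2), the XOR of the $3L$ answers is $f(x)$.

Any two shares are uniform and independent, and $\beta_k$ masks $\Phi(z)$. So each query is uniformly distributed, whatever $x$ is. Its length is $O(N^2\log N)$.

For the code, pad all queries to the same length with random bits, and concatenate the answer tables of the $q=3L$ servers. This encoding is linear in $f$. The decoder reads one uniformly distributed position from each table, so a union bound gives error at most $q\delta$. ∎

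## 3. Three passes

**Lemma 9.** Suppose that $y_1,\dots,y_k\in R$, with $k\ge1$, arrive in this order in each of three passes. There is a procedure on at most $(3k+1)^k$ catalytic registers over $R$ with two properties.

- It restores all the registers.
- The product $y_1\cdots y_k$ is a fixed integer linear combination of the register contents at the ends of the three passes. The coefficients depend only on $k$.

*Proof.* We store an element of a partially commutative algebra.

**The algebra.** Take $3k$ letters $e_t$, indexed by $t\in\mathbb Z/3k\mathbb Z$. The *type* of $e_t$ is $t\bmod k$, taken in $\{1,\dots,k\}$. Write $y_t$ for the input of that type. Two letters *commute* if the cyclic distance between their indices is less than $k$.

A *trace* is a word in which no type repeats, considered up to swaps of adjacent commuting letters. (Such equivalence classes go back to Cartier and Foata [CF69].) There are at most $(3k+1)^k$ traces.

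Let $\mathcal A$ be the $R$-algebra with the traces as a basis. The product of two traces is their concatenation, or zero if a type repeats. Write $X[\omega]$ for the coefficient of the trace $\omega$ in $X\in\mathcal A$.

Use one catalytic register for each nonempty trace, and fix the coefficient of the empty trace to be the constant 1. The memory then represents an element $X\in\mathcal A$.

Put $g_t=1+y_te_t$. Since $e_t^2=0$, its inverse is $1-y_te_t$. Right multiplication by $g_t^{\pm1}$ can be done in place: for each trace $\omega$ that avoids the type of $e_t$, add $\pm y_tX[\omega]$ to $X[\omega e_t]$.

**The procedure.** At step $t=1,\dots,3k$, the current input is $y_t=y_{t-k}$. Perform

$$X\leftarrow X\,g_{t-k}^{-1}\,g_t .$$

Let $X_t$ be the memory after step $t$, and put $W_t=g_{t-k+1}\cdots g_t$. Any $k$ consecutive letters commute, so $W_{t-1}g_{t-k}^{-1}g_t=W_t$. With $Y=X_0W_0^{-1}$, it follows that

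$$X_t=YW_t\qquad(0\le t\le3k). \tag{3}$$

Since $W_{3k}=W_0$, the memory is restored. Note also that $Y[\emptyset]=1$.

**Final letters.** For $h=1,2,3$, let $B_h=\{e_{(h-1)k+1},\dots,e_{hk}\}$. Call a letter *final* in $\omega$ if some word representing $\omega$ ends with it. Swaps preserve the order of noncommuting letters, so any two final letters commute.

We claim that for every trace, some block $B_h$ contains none of its final letters. Otherwise there would be pairwise commuting letters $e_i$, $e_{k+j}$, $e_{2k+l}$ with $i,j,l\in[k]$. The three commutations require $j<i$, $l<j$ and $i<l$, which is impossible.

**Recovering the product.** Let $S(\omega)$ be the set of types absent from $\omega$, and define

$$\mu(\omega)=Y[\omega]\prod_{j\in S(\omega)}y_j .$$

We show that every $\mu(\omega)$ is a fixed integer combination of coordinates of $X_k$, $X_{2k}$ and $X_{3k}$. This suffices, because $\mu(\emptyset)=y_1\cdots y_k$.

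Use induction on $|S(\omega)|$. Choose a block $B_h$ containing no final letter of $\omega$. Let $J$ consist of the letters of $B_h$ whose types lie in $S(\omega)$. For $I\subseteq B_h$, write $e_I$ for the product of its letters and $y_I$ for the product of the corresponding inputs. Then

$$W_{hk}=\sum_{I\subseteq B_h}y_Ie_I .$$

We compute the coefficient of $\omega e_J$ in $YW_{hk}$. If $\omega'e_I=\omega e_J$, then every letter of $I$ is final in $\omega e_J$. A letter of $\omega$ that is final in $\omega e_J$ is also final in $\omega$, as one sees by deleting the letters of $J$. By the choice of $B_h$, this forces $I\subseteq J$. Deleting $I$ then gives $\omega'=\omega e_{J\setminus I}$. Conversely, every $I\subseteq J$ gives such a factorization. Hence (3) yields

$$X_{hk}[\omega e_J]=\sum_{I\subseteq J}Y[\omega e_{J\setminus I}]\,y_I=\mu(\omega)+\sum_{I\subsetneq J}\mu(\omega e_{J\setminus I}).$$

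Every trace in the last sum has fewer absent types than $\omega$, and the sum is empty when $S(\omega)=\emptyset$. Solving for $\mu(\omega)$ completes the induction. ∎

**Proof of Theorem 2.** Run Lemma 9 in parallel, on separate registers, for every nonconstant monomial of degree at most $D$. This uses at most $(N+1)^D(3D+1)^D=N^{O(D)}$ registers.

Initialize one clean accumulator to the constant term of $f$. At the end of each pass, add that pass's part of each linear combination, multiplied by the coefficient of the monomial in $f$. After three passes the accumulator holds $f(x)$.

For constant $D$, the procedures of Lemma 9 have constant size and can be hard-wired. Looping over the monomials takes $O(\log N)$ bits. Each coefficient of $f$ is an alternating sum of at most $2^D$ of its values. This gives the uniform statement. ∎

## 4. Two passes

Split the stream into three consecutive segments of fixed lengths. Let them be determined by independent uniform inputs $a\in A$, $b\in B$ and $c\in C$. For a complex function $g$ on $A\times B\times C$, define

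$$\operatorname{disc}(g)=\sup\big|\mathbb E\,g(a,b,c)\,\phi_1(b,c)\,\phi_2(a,c)\,\phi_3(a,b)\big|,$$

where the supremum is over complex functions $\phi_i$ of modulus at most 1. This is the number-on-the-forehead discrepancy of Babai, Nisan and Szegedy [BNS92].

A streaming algorithm does not ordinarily see two segments at once. We show that, because it must restore its memory, a two-pass catalytic algorithm is still limited by this measure.

**Lemma 10.** Let $\psi$ map outputs to complex numbers of modulus 1. If a randomized two-pass algorithm computes $f(a,b,c)$ with $s$ clean bits, then

$$\operatorname{disc}(\psi\circ f)\ge 2^{-73s}/12 .$$

*Proof.* Let the catalytic string $\tau$ be uniform among its $M$ possible values. Fix the coins so that the error over $(\tau,a,b,c)$ is at most $1/3$. Name three configurations of the run, and let $o$ be its output:

$$\tau\xrightarrow{\ a\ }X\xrightarrow{\ b,c\ }Y\xrightarrow{\ a,b\ }Z\xrightarrow{\ c\ }(\tau,o).$$

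The first two arrows form pass one and the last two form pass two.

**Step 1: the run is almost reversible.** Given $a,b,c$, each configuration determines $\tau$, since one can finish the run. There are at most $2^sM$ configurations. So, conditioned on any subset of the inputs, each of $X,Y,Z$ has entropy between $\log M$ and $\log M+s$.

Since $Y$ is a function of $(X,b,c)$, we have $H(X\mid Y,b,c)=H(X\mid b,c)-H(Y\mid b,c)$. The same reasoning applies to the next two arrows, and gives

$$H(X\mid Y,b,c)\le s,\qquad H(Y\mid Z,a,b)\le s,\qquad H(Z\mid\tau,c)\le s. \tag{4}$$

**Step 2: a second run.** Keep $\tau,a,c$ fixed. Choose $b'$ uniformly among the middle inputs that lead to the same $Z$ as $b$ does. Let $\rho$ be the fraction of $B$ consisting of such inputs. By (4),

$$\mathbb E\log(1/\rho)=H(Z\mid\tau,a,c)\le s. \tag{5}$$

The tuple $(\tau,a,b',c)$ is again uniform. Its run has the same $X$ and the same $Z$ as the first run. Let $Y'$ be its configuration after pass one, and put $W=(b',Y')$.

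We show that, given $W$, each of $X,Y,Z$ is nearly determined by a single input. First, $Z$ is a function of $(W,a)$. Second, applying (4) to the second run gives

$$H(X\mid W,c)\le s. \tag{6}$$

Now consider $Y$. It is a function of $(X,b,c)$, so $H(Y\mid W,b,c)\le s$ by (6). Since $(W,a)$ determines $Z$, (4) also gives $H(Y\mid W,b,a)\le s$.

The tuple $(W,a,c)$ determines $\tau$. Hence, by (5),

$$H(W,a,b,c)=H(\tau,a,b,b',c)\ge\log\big(M|A||B|^2|C|\big)-s .$$

Also $H(W,b)\le\log(M|B|^2)+s$. Therefore $H(a,c\mid W,b)\ge\log(|A||C|)-2s$, which implies $I(a;c\mid W,b)\le2s$. It follows that

$$\begin{aligned}H(Y\mid W,b)&=H(Y\mid W,b,a)+I(Y;a\mid W,b)\\&\le H(Y\mid W,b,a)+I(c;a\mid W,b)+H(Y\mid W,b,c)\le4s.\end{aligned}\tag{7}$$

**Step 3: short descriptions.** For each value of $(W,c)$, order all configurations by decreasing conditional probability of being $X$. Break ties arbitrarily, and use any order if the condition has probability zero. Let $i$ be the rank of the actual $X$. Define the rank $j$ of $Y$ given $(W,b)$ in the same way.

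A value of rank $i$ has conditional probability at most $1/i$. So (6) and (7) give $\mathbb E\log i\le s$ and $\mathbb E\log j\le4s$. Let $\mathcal G$ be the event

$$i\le2^{12s},\qquad j\le2^{48s},\qquad\rho\ge2^{-12s}.$$

By Markov's inequality, each of these conditions fails with probability at most $1/12$. Hence $\Pr[\mathcal G]\ge3/4$, and

$$\operatorname{Re}\,\mathbb E\big[\psi(f)\,\overline{\psi(o)}\,\mathbf 1_{\mathcal G}\big]\ge\frac34-2\cdot\frac13=\frac1{12}. \tag{8}$$

**Step 4: factorization.** Fix a value $\theta=(b',Y',i,j)$. It determines the following functions.

- $X_\theta(c)$ is the configuration of rank $i$ given $(W,c)$.
- $Y_\theta(b)$ is the configuration of rank $j$ given $(W,b)$.
- $Z_\theta(a)$ is the result of reading $a,b'$ in pass two, starting from $Y'$.
- $\tau_\theta(a,c)$ and $o_\theta(a,c)$ are the catalytic string and the output obtained by then reading $c$.

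For given $a,b,c$, the value $\theta$ can occur exactly when the following three conditions hold.

1. In pass one, reading $b,c$ from $X_\theta(c)$ gives $Y_\theta(b)$.
2. In pass one, reading $a$ with initial string $\tau_\theta(a,c)$ gives $X_\theta(c)$, and then reading $b',c$ gives $Y'$.
3. In pass two, reading $a,b$ from $Y_\theta(b)$ gives $Z_\theta(a)$.

Indeed, if $\theta$ occurs, restoration forces $\tau=\tau_\theta(a,c)$, and the conditions describe the two runs. Conversely, the conditions exhibit two runs from this $\tau$ that share $Z$ and produce $\theta$.

The three conditions depend only on $(b,c)$, on $(a,c)$ and on $(a,b)$, respectively. When they hold,

$$\Pr[\theta\mid a,b,c]=\frac1{M\,|B|\,\rho}.$$

Here $\rho$ is determined by $\tau_\theta(a,c)$, $a$, $c$ and $Z_\theta(a)$, so it too depends only on $(a,c)$.

The contribution of $\theta$ to the expectation in (8) is therefore the average of $\psi(f)$ times three functions, each of two inputs. Since $\rho\ge2^{-12s}$ on $\mathcal G$, its modulus is at most

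$$\frac{2^{12s}}{M|B|}\operatorname{disc}(\psi\circ f).$$

At most $|B|\cdot2^sM\cdot2^{60s}$ values of $\theta$ contribute. Summing over them gives $1/12\le2^{73s}\operatorname{disc}(\psi\circ f)$. ∎

**Proof of Theorem 3.** We use the standard estimate of [BNS92]. Let $T$ be a trilinear form over $\mathbb F_2$. Apply Cauchy–Schwarz twice, duplicating $a$ to remove $\phi_1$ and then duplicating $b$ to remove $\phi_2$. The remaining factors $\phi_3$ do not depend on $c$. Thus

$$\operatorname{disc}\big((-1)^T\big)^4\le\mathbb E_{a,a',b,b'}\Big|\mathbb E_c(-1)^{T(a+a',\,b+b',\,c)}\Big|=\Pr_{a,b}\big[T(a,b,\cdot)\equiv0\big]. \tag{9}$$

*Frequency moments.* Let $a,b,c\in\{0,1\}^r$. Position $i$ of the first segment contains item $i$ if $a_i=1$. Otherwise it contains an item reserved for that position. Encode $b$ and $c$ in the same way, with their own reserved items. The stream has length $3r$ and the universe has size $4r$.

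Put $h=a_i+b_i+c_i$. Coordinate $i$ contributes $h^k+3-h$ to $F_k$, with the convention $0^0=0$. In the multilinear expansion of this contribution, the coefficient of $a_ib_ic_i$ is

$$\lambda=3^k-3\cdot2^k+3 .$$

This is positive for $k=0$ and for $k\ge3$. So $F_k$ equals $\lambda\sum_ia_ib_ic_i$ plus terms that each depend on at most two of $a,b,c$.

Take $\psi(o)=\exp(\pi\sqrt{-1}\,o/\lambda)$. The extra terms become factors of modulus 1, which can be absorbed into the $\phi_i$. By (9), $\operatorname{disc}(\psi\circ F_k)\le(3/4)^{r/4}$. Lemma 10 gives $s=\Omega(r)$.

*Triangles.* Let $r$ be even, and let $a,b,c$ be the three $r\times r$ adjacency matrices of a tripartite graph. To keep the segment lengths fixed, replace each absent edge by the corresponding edge of a separate bipartite graph, one for each segment. The resulting graph has $9r$ vertices and $\operatorname{tr}(abc)$ triangles.

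Take $\psi(o)=(-1)^o$. The right side of (9) is the probability that $ab=0$ over $\mathbb F_2$. If $a$ has rank at most $r/2$, then some $r/2$ of its rows span the others, which has probability at most $2^r2^{-r^2/4}$. If $a$ has larger rank, then $ab=0$ with probability at most $2^{-r^2/2}$. The discrepancy is thus $2^{-\Omega(r^2)}$, and Lemma 10 gives $s=\Omega(r^2)$. ∎

## 5. Six passes with quasipolynomial memory

We use the structure theorem of [BPP26, Theorem 11], whose construction is described in their Section 1.2.

> For every $N$ there are an odd prime $p$, a set $E$ of pads divided into ordered stages, and a family $\mathcal T$ of subsets of $[N]$, with $(|E|+|\mathcal T|)\log p=N^{O(\log N)}$. Each $e\in E$ has an index $i(e)\in[N]$ and names a bit $\gamma_e$ of $(\alpha,\beta)\in\{0,1\}^N\times\mathbb F_p^E$. This bit is either a bit of $\alpha$ or a binary digit of a pad from an earlier stage.
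>
> For every Boolean $f$ there are $\mathbb F_p$-valued functions $a_f$ and $c_T$ such that, for all $x,\alpha,\beta$,
> $$f(x)=a_f(u,v)+\sum_{T\in\mathcal T}c_T(\alpha,\beta)\,\chi_T(u).$$
> Here $u=x\oplus\alpha$, $\ v_e=\beta_e+(-1)^{u_{i(e)}}\gamma_e$, and $\chi_T(u)=(-1)^{\sum_{i\in T}u_i}$.

There are $\Theta(\log N)$ stages. We observe that once $u$ is in memory, all of them can be generated with one further pass.

**Proof of Theorem 5.** Use catalytic registers $U$, $(B_e)_{e\in E}$ and $(S_T)_{T\in\mathcal T}$. The first two initially hold $\alpha$ and $\beta$, and each $S_T$ holds an element of $\mathbb F_p$.

1. Compute $y_1=-\sum_Tc_T(\alpha,\beta)S_T$. In pass one, XOR $x$ into $U$. Then add $\chi_T(u)$ to each $S_T$.
2. In pass two, return $U$ to $\alpha$. Compute $y_2=\sum_Tc_T(\alpha,\beta)S_T$.
3. In pass three, change $U$ to $u$ again, and then restore the $S_T$. Next go through the stages from last to first. Whenever $\gamma_e$ is a digit of a pad, add $(-1)^{u_{i(e)}}\gamma_e$ to $B_e$. That pad belongs to an earlier stage, so it still has its initial value.
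4. In pass four, treat the remaining pads. When $x_l$ arrives, we know $\alpha_l=u_l\oplus x_l$ and can update every $B_e$ that names this bit. Now $B=v$. Compute $y_3=a_f(u,v)$.
5. In pass five, undo pass four. Then undo the other changes to $B$, going from the first stage to the last.
6. In pass six, restore $U$.

The memory is restored, and $y_1+y_2+y_3=f(x)$ in $\mathbb F_p$.

We need not store the $y_i$ exactly. Multiply each by $(p-1)/2$ in $\mathbb F_p$, and divide its representative in $\{0,\dots,p-1\}$ by $p$. Modulo 1, the three resulting numbers sum to $0$ if $f(x)=0$, and to a number in $[1/3,1/2)$ if $f(x)=1$. Rounding each down to a multiple of $1/16$ lowers the sum by less than $3/16<1/3$. So twelve clean bits distinguish the two cases.

Finally, we represent the registers on a binary tape. Let $Q$ be the number of possible contents of all the registers together, and use $\lceil\log Q\rceil$ catalytic bits. Read as an integer, the tape is less than $2Q$. If it is at least $Q$, subtract $Q$, record this in one clean bit, and add $Q$ back at the end. ∎

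## 6. What remains open

We do not know whether a constant number of passes and polynomial catalytic memory suffice simultaneously for every function.

Our algorithms for functions of high degree are not time-efficient. In particular, we do not obtain a uniform algorithm for graph reachability with logarithmic clean memory and few passes.

For $F_0$, three passes are necessary, and they suffice with unrestricted catalytic memory. With polynomial catalytic memory, the answer is three or four.

## References

- **[AFMSV25]** Y. Alekseev, Y. Filmus, I. Mertz, A. Smal, A. Vinciguerra. Catalytic computing and register programs beyond log-depth. MFCS 2025.
- **[BCC+26]** R. Becker, S. Chakraborty, D. Chanda, A. Pavan, N. V. Vinodchandran. Computing over data streams using catalytic space. arXiv:2607.08559.
- **[BCKLS14]** H. Buhrman, R. Cleve, M. Koucký, B. Loff, F. Speelman. Computing with a full memory: catalytic space. STOC 2014.
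- **[BNS92]** L. Babai, N. Nisan, M. Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. JCSS 45, 1992.
- **[BPP26]** M. Ball, V. Podolskii, M. Prior. Quasipolynomial-size private simultaneous messages, improved PIR and LDC. arXiv:2612.15483.
- **[CF69]** P. Cartier, D. Foata. Problèmes combinatoires de commutation et réarrangements. Lecture Notes in Mathematics 85, 1969.
- **[CGKS98]** B. Chor, O. Goldreich, E. Kushilevitz, M. Sudan. Private information retrieval. JACM 45, 1998.
- **[CM24]** J. Cook, I. Mertz. Tree evaluation is in space $O(\log n\cdot\log\log n)$. STOC 2024.
- **[HPR26]** A. Henzinger, E. Pyne, S. Ragavan. Catalytic tree evaluation from matching vectors. arXiv:2602.14320.
- **[KKK26]** T. Kaplan, N. Kaplan, H. Kaplan. Streaming with catalytic memory. ESA 2026; arXiv:2607.09475.
- **[Pot17]** A. Potechin. A note on amortized branching program complexity. CCC 2017.
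- **[PSW25]** E. Pyne, N. Sheffield, W. Wang. Catalytic communication. ITCS 2025.
- **[Vin26]** A. Vinciguerra. An operator approach to register programs for catalytic computing. arXiv:2609.18692.
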